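\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\sN}{\mathsf N}
\newcommand{\sn}{\mathsf n}
\newcommand{\st}{\mathsf t}
\newcommand{\sw}{\mathsf w}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The second moment of $GL_3$ $L$-functions]{The exponent $5/4$ for the second moment of $GL_3$ $L$-functions on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the second moment up to height $T$ of the $L$-function of a Hecke cusp form for $SL_3(\Z)$ is $O(T^{5/4+\eps})$. This improves the exponent $4/3$ of Dasgupta, Leung, and Young. The proof expresses the moment through a Fourier coefficient along the center of the Heisenberg group and bounds the norm of an associated Poincar\'e series. Consequences include the exponent $5/9$ in the Rankin--Selberg problem, sharper subconvexity bounds for self-dual forms, and an estimate for averaged shifted convolution sums.
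\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
Fix a Hecke cusp form $f$ for $SL_3(\Z)$, of any archimedean type, with Fourier coefficients $\lambda(m,n)$. Put $\lambda(n)=\lambda(1,n)$ and $L(f,s)=\sum_n\lambda(n)n^{-s}$. Our main result is the following.

\begin{theorem}\label{thm:main}
For $T\ge1$ and $\eps>0$ we have
\[
\int_{-T}^{T}|L(f,1/2+it)|^2\,dt\ll_{f,\eps}T^{5/4+\eps}.
\]
\end{theorem}

The trivial exponent, which comes from the mean value theorem for Dirichlet polynomials, is $3/2$. Pal \cite{Pal} was the first to lower it, and the best exponent in the literature is $4/3$, due to Dasgupta, Leung, and Young \cite{DLY}. Aggarwal, Leung, and Munshi \cite{ALM} obtained the bound $T^{5/4+\eps}$ for the integral over $[T,T+T^{2/3}]$. Theorem \ref{thm:main} gives the same bound for the whole interval.

The analogous problem for the minimal Eisenstein series is the sixth moment of $\zeta$. There the exponent $5/4$ follows from Heath-Brown's twelfth moment \cite{HB}, and it was lowered only recently, to $5/4-1/60$, by de Faveri and Pandey \cite{dFP}. Both arguments use the factorization of $\zeta^3$. The Lindel\"of hypothesis predicts the exponent $1$ in Theorem \ref{thm:main}. We do not reach this, and Section \ref{sec:outline} indicates where the method stops.

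The papers \cite{ALM,DLY,Pal} start from the delta method. We work instead with a specially chosen vector in the representation generated by $f$. A large sieve inequality from \cite{DLY} remains an essential input, which we use on a set of major arcs.

Theorem \ref{thm:main} also controls shifted convolution sums on average.

\begin{theorem}\label{thm:shift}
Let $V$ be a fixed smooth function of compact support in $(0,\infty)^2$. For $1\le H\le N$,
\[
\sum_{n,k}\lambda(n)\lambda(n+k)V\Big(\frac nN,\frac kH\Big)\ll_{f,V,\eps}N^{5/4+\eps}H^{-1/4}.
\]
The same holds with $\overline{\lambda(n+k)}$ in place of $\lambda(n+k)$.
\end{theorem}

This improves the bound $N^{\eps}(N^{4/3}H^{-1/3}+NH^{1/2})$ of \cite{DLY}. It is stronger than the bound of R.~Pal and S.~Pal \cite{PP} when $H>N^{3/14}$, while theirs is stronger for smaller $H$.

The next two applications are deduced as in \cite{DLY}.

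\begin{corollary}[Rankin--Selberg problem]\label{cor:RS}
Let $g$ be a holomorphic or Maass Hecke cusp form for $SL_2(\Z)$. Then
\[
\sum_{n\le x}|\lambda_g(n)|^2=\frac{L(\mathrm{sym}^2g,1)}{\zeta(2)}\,x+O_{g,\eps}(x^{5/9+\eps}).
\]
\end{corollary}

The classical exponent $3/5$ was first improved by Huang \cite{Hua}, and \cite{DLY} gives $4/7$.

\begin{corollary}\label{cor:LNQ}
Let $f$ be a self-dual Hecke--Maass cusp form for $SL_3(\Z)$, and let $u_j$ run over the even Hecke--Maass cusp forms for $SL_2(\Z)$, with spectral parameters $t_j$. For $T^\eps\le M\le T^{1-\eps}$,
\[
\sum_{|t_j-T|\le M}L(f\otimes u_j,1/2)+\int_{T-M}^{T+M}|L(f,1/2+it)|^2dt\ll_{f,\eps}T^{\eps}\big(MT+T^{9/8}M^{-1/8}\big).
\]
Consequently $L(f\otimes u_j,1/2)\ll_{f,\eps}t_j^{10/9+\eps}$ and $L(f,1/2+it)\ll_{f,\eps}(1+|t|)^{5/9+\eps}$.
\end{corollary}

This comes from inserting Theorem \ref{thm:main} into the work of Lin, Nunes, and Qi \cite{LNQ}. The corresponding exponents in \cite{DLY} are $8/7$ and $4/7$.

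\subsection{Notations}
Implied constants may depend on $f$, on fixed weight functions, and on $\eps$, whose value may change from line to line. We write $e(x)=e^{2\pi ix}$ and $\rad(d)=\prod_{p\mid d}p$, and $d\sim D$ means $D\le d<2D$. In Sections \ref{sec:prelim}--\ref{sec:minor}, $T$ is large and
\[
Y=T^{1/4}.
\]
A quantity is \emph{negligible} if it is $O_j(T^{-j})$ for all $j$. A function of $t\asymp T$ is \emph{flat} if its $j$th derivative is $O_j(T^{-j})$ for all $j\ge0$. We put $\vartheta(t)=t\log(t/2\pi e)$.

Let $G=SL_3(\R)$, identified with $GL_3(\R)/\R^\times$, and let $\Gamma=SL_3(\Z)$. Let $\sN$ be the upper triangular unipotent subgroup of $G$, let $\Gamma_\infty=\sN(\Z)$, and put
\[
\sn(x,y,z)=\begin{pmatrix}1&x&z\\&1&y\\&&1\end{pmatrix},\qquad \st(r)=r^{-1/3}\diag(1,r,1).
\]
The matrix units $E_{ij}$ act on functions on $G$ by differentiation on the right.

\subsection{Outline of the proof}\label{sec:outline}
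By Plancherel's formula, the moment is about $T^2$ times the integral over $u$ of
\[
\Big|\sum_{n\asymp uT}\frac{\lambda(n)}{n}e\Big(-\frac nu\Big)\Big|^2 .
\]
Sums of this shape make up the Fourier coefficient
\begin{equation}\label{eq:Zdef}
\mathcal Z\phi(g)=\int_0^1\phi(\sn(0,0,z)g)e(-z)\,dz
\end{equation}
of a vector $\phi$ in the representation generated by $f$. We choose $\phi$ with $\|\phi\|^2\asymp T^{-1}$ such that the integral of $|\mathcal Z\phi|^2$ over the orbits $\Gamma_\infty\backslash\sN\st(r)$ is about $T^{-2}Y^{-1}$ times the moment.

The point of the choice is that $\phi$ varies slowly in the four directions
\begin{equation}\label{eq:Xdef}
X_1=E_{11}-E_{33},\qquad X_2=E_{21}+E_{32},\qquad X_3=Y^{-1}E_{21},\qquad X_4=YE_{31}.
\end{equation}
For $X_2$ this depends on a cancellation, since $E_{21}$ and $E_{32}$ each enlarge $\phi$ by a factor $Y$. Thickening the orbits with $r$ in a dyadic range along these directions gives a subset of $\Gamma_\infty\backslash G$ of volume $\asymp1$. If this set injected into $\Gamma\backslash G$, the moment would be at most about $T^2Y\|\phi\|^2\asymp T^{5/4}$.

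The set does not inject, and we measure its overlaps by the norm of a Poincar\'e series. After averaging over $z$, the overlaps at $\sn(x,y,z)\st(r)$ correspond to rational points in a thin tube about $(x,y)$. For most $(x,y)$ the spacing of Farey fractions shows that there are few of them. Near rational points of small denominator there are too many. We reduce their weight using cancellation in Kloosterman sums. The remaining $(x,y)$ have $x$ or $y$ on a set of major arcs, where Voronoi summation and the large sieve of \cite{DLY} suffice.

Heuristically, the same construction with a free parameter $Y$ leads to $Y^5+T^2Y^{-3}$, where the second term counts the generic overlaps. To go below $5/4$ in this way one would need cancellation among those overlaps, and we have not been able to prove any.

Bounding periods by thickening their support and using Sobolev norms is an idea of Bernstein and Reznikov \cite{BR} and Venkatesh \cite{Ven}. The use of approximately invariant test vectors follows Jana and Nelson \cite{JN} and Nelson \cite{Nel}. The unfolding of $GL_3$ Poincar\'e series goes back to \cite{BFG}. Our treatment of the long Weyl element is related to work of Young \cite{You} and of Blomer and Buttcane \cite{BB} on the spectral large sieve. The device of saving only $p^{1/2}$ at each prime is taken from \cite{DLY}.

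\section{Preliminaries and background}\label{sec:prelim}

\subsection{Whittaker functions}
Let $\mathcal W$ be the Whittaker model of the smooth vectors in the irreducible representation of $G$ generated by $f$. Thus $W(\sn(x,y,z)g)=e(x+y)W(g)$ for $W\in\mathcal W$. We embed $GL_2$ in the upper left corner of $GL_3$, write $\sN_2$ for its upper unipotent subgroup, and set
\[
K_W(a,\xi,\ell)=W\begin{pmatrix}a&0\\ \ell&\xi\end{pmatrix}\qquad(a\xi\ne0).
\]
We use three standard facts. For the first two see \cite[Ch.~6]{Gol} and \cite[\S4]{JS}, and for the third see \cite[Prop.~5]{Jac}.

\begin{lemma}\label{lem:whit}
\begin{enumerate}
\item For $W\in\mathcal W$, the series
\[
\phi_W(g)=\sum_{\delta\in\sN_2(\Z)\backslash SL_2(\Z)}\ \sum_{m\ge1}\sum_{n\ne0}\frac{\lambda(m,|n|)}{m|n|}W(\diag(mn,m,1)\,\delta g)
\]
converges absolutely and locally uniformly to a smooth function in $L^2(\Gamma\backslash G)$. The map $W\mapsto\phi_W$ commutes with the $E_{ij}$.
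\item There is a constant $c_f>0$ such that
\[
\|\phi_W\|^2=c_f\iiint|K_W(a,\xi,\ell)|^2\,\frac{da\,d\xi\,d\ell}{a^2|\xi|}.
\]
\item Every smooth function on $GL_2(\R)$ that transforms by $e(x)$ on the left under $\sN_2(\R)$ and has compact support modulo $\sN_2(\R)$ is the restriction of some $W\in\mathcal W$.
\end{enumerate}
\end{lemma}

\subsection{The functional equation and Voronoi summation}
Call a meromorphic function a \emph{gamma factor} if its poles lie in a region $\operatorname{Re}s>0$, $\operatorname{Im}s\ll1$, and if it is $O((1+|s|)^{-3\operatorname{Re}s})$ in vertical strips away from the poles. We have
\begin{equation}\label{eq:FE}
L(f,1/2+s)=\mathcal X(s)L(\bar f,1/2-s),
\end{equation}
where $L(\bar f,s)=\sum_n\overline{\lambda(n)}n^{-s}$ and $\mathcal X$ is a gamma factor with $|\mathcal X(it)|=1$. By Stirling's formula, $\mathcal X(it)e^{3i\vartheta(t)}$ is flat.

\begin{lemma}[{\cite[Thm.~1.18]{MS}}]\label{lem:vor}
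There are gamma factors $\mathcal X_\pm$, depending only on $f$, such that for $(a,c)=1$ and $h\in C_c^\infty(0,\infty)$ with Mellin transform $\widetilde h$,
\begin{multline*}
\sum_n\lambda(n)e\Big(\frac{an}c\Big)h(n)=\sum_\pm\sum_{n_1\mid c}\sum_{n_2\ge1}\frac{\lambda(n_2,n_1)}{(cn_2)^{1/2}}S(\bar a,\pm n_2;c/n_1)\\
\times\frac1{2\pi i}\int_{(0)}\mathcal X_\pm(s)\Big(\frac{n_1^2n_2}{c^3}\Big)^s\widetilde h(1/2+s)\,ds .
\end{multline*}
\end{lemma}

\subsection{Average bounds on Fourier coefficients}
Rankin--Selberg theory and \cite[Lemma 2.7]{DLY} give, respectively,
\begin{equation}\label{eq:RS}
\sum_{n_1^2n_2\le M}|\lambda(n_1,n_2)|^2\ll M,\qquad \sum_{n_1^2n_2\asymp M}\frac{|\lambda(n_1,n_2)|^2}{n_1n_2}\ll M^\eps .
\end{equation}
Recall also that $|\lambda(n_1,n_2)|=|\lambda(n_2,n_1)|$.

\subsection{Large sieve inequalities}
We use the mean value theorem in the form \cite{Gal}
\begin{equation}\label{eq:MVT}
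\int_{-U}^U\Big|\sum_na_nn^{it}\Big|^2dt\ll\sum_n(U+n)|a_n|^2 .
\end{equation}

\begin{lemma}[{\cite[Lemma 4.9 and Theorem 4.10]{DLY}}]\label{lem:DLY}
Let $1\le D,M,Q,U,X\le T^{O(1)}$ with $D\ll Q$. Let $\mathcal I$ be an interval of length $U$, and suppose $\sum_n|a_n|^2=1$. For either sign put
\[
\mathcal S(d)=\sum_{\substack{b\asymp Q/X\\(b,d)=1}}\int_{\mathcal I}\Big|\sum_{n\asymp M/X^2}a_nS(\pm\bar d,n;b)n^{it}\Big|^2dt .
\]
Then
\begin{equation}\label{eq:LS1}
\sum_{d\sim D}\mathcal S(d)\ll\frac QX(Q^2U+M),
\end{equation}
and for each $d\sim D$,
\begin{equation}\label{eq:LS2}
\mathcal S(d)\ll T^\eps\frac QX\bigg(M+\frac{dQ^2U^2}{\sqrt{\rad(d)M}}+Q\sqrt{\frac{M}{\rad(d)}}\bigg).
\end{equation}
\end{lemma}

In \cite{DLY} the integral is over $t\asymp U$. Absorbing a factor $n^{it_0}$ into $a_n$ gives an arbitrary interval.

\subsection{Twisted Kloosterman sums and radicals}
If $q>1$ is a power of a prime $p\nmid ab$ and $\chi$ is a character modulo $q$, then
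\begin{equation}\label{eq:twisted}
\Big|\sum_{t\in(\Z/q\Z)^\times}\chi(t)e\Big(\frac{at+b\bar t}q\Big)\Big|\le\frac{2q}{\sqrt p}.
\end{equation}
For $J\ge1$ and any positive integer $l$,
\begin{equation}\label{eq:rad}
\sum_{j\le J}\rad(jl)^{-1/2}\ll(Jl)^\eps J^{1/2}\rad(l)^{-1/2}.
\end{equation}
These are \cite[Lemmas 2.9 and 2.10]{DLY}. We also use the fact that $O(T^\eps)$ integers up to $T$ have a given radical.

\subsection{Archimedean analysis}
For a fixed $w\in C_c^\infty(0,\infty)$ let
\[
\mathcal V_w(s)=\int_0^\infty\xi^{s-3/2}e(-\xi)w(\xi/T)\,d\xi .
\]
Stationary phase at $\xi=\tau/2\pi$ (see \cite{KPY}) shows that, for bounded $\sigma$ and every $j$,
\begin{equation}\label{eq:SP}
\mathcal V_w(\sigma+i\tau)=T^{\sigma-1}e^{i\vartheta(\tau)}V_{w,\sigma}(\tau)+O_j((T+|\tau|)^{-j}).
\end{equation}
Here $V_{w,\sigma}$ is flat and vanishes unless $\tau/2\pi T\in\operatorname{supp}w$. Moreover $|V_{w,0}(\tau)|\asymp1$ wherever $w(\tau/2\pi T)=1$.

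\begin{lemma}\label{lem:convert}
Let $b_n$ be supported on $n\asymp N$, and let $\Theta\ge1$. For every $j\geq 0$,
\[
\int_{|\theta|\le\Theta/N}\Big|\sum_nb_ne(n\theta)\Big|^2d\theta\ll_j\int_\R\Big|\sum_nb_nn^{-1/2-it}\Big|^2\Big(1+\frac{|t|}\Theta\Big)^{-2j}dt .
\]
\end{lemma}

\begin{proof}
Let $\beta\in L^2[-\Theta/N,\Theta/N]$ have norm $1$. Put $h(\xi)=\xi^{1/2}V(\xi/N)\int\beta(\theta)e(\xi\theta)d\theta$, where $V\in C_c^\infty(0,\infty)$ is fixed and $V(n/N)=1$ whenever $b_n\ne0$. Plancherel's formula gives $\int|(\xi\partial_\xi)^jh|^2d\xi/\xi\ll_j\Theta^{2j}$. Hence $\int|\widetilde h(it)|^2(1+|t|/\Theta)^{2j}dt\ll_j1$. Now
\[
\int\beta(\theta)\sum_nb_ne(n\theta)\,d\theta=\frac1{2\pi}\int\widetilde h(it)\sum_nb_nn^{-1/2-it}\,dt,
\]
and the lemma follows from Cauchy's inequality and duality.
\end{proof}

\section{Initial setup}\label{sec:setup}

\subsection{From the moment to exponential sums}
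Fix a nonnegative $w\in C_c^\infty(1/2,3)$ equal to $1$ on $[2/3,5/2]$. Fix also a nonnegative $w_0\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and write $w_0(x)=\int\omega(v)e^{ivx}dv$. For $u,r>0$ and real $v$ define
\begin{align*}
F(u,r)&=\sum_{n\ge1}\frac{\lambda(n)}ne\Big(-\frac nu\Big)w\Big(\frac n{uT}\Big)w_0\Big(Y\log\frac n{u^3r^2}\Big),\\
F_v(u)&=\sum_{n\ge1}\frac{\lambda(n)}ne\Big(-\frac nu\Big)w\Big(\frac n{uT}\Big)\Big(\frac n{u^3}\Big)^{iv},
\end{align*}
and let both vanish for $u\le0$. Note that $F(u,r)=0$ unless $Y^2/2\le ru\le2Y^2$. We have
\begin{equation}\label{eq:Fv}
F(u,r)=\frac1Y\int\omega(v/Y)r^{-2iv}F_v(u)\,dv,
\end{equation}
and therefore
\begin{equation}\label{eq:rPlanch}
\int_0^\infty|F(u,r)|^2\frac{dr}r=\frac\pi{Y^2}\int|\omega(v/Y)F_v(u)|^2dv .
\end{equation}
Since $L(f,s)$ is entire, Mellin inversion gives, for any $\sigma$,
\begin{equation}\label{eq:Mellin}
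F_v(u)=\frac1{2\pi i}\int_{(\sigma)}L(f,1/2+s)\mathcal V_w(s+iv)u^{s-1/2-2iv}ds .
\end{equation}

\begin{lemma}\label{lem:tails}
For $|v|\le Y$,
\[
T^{-2}\int_{2\pi T}^{4\pi T}|L(f,1/2+it)|^2dt\ll\int_{2Y}^{Y^3/2}|F_v(u)|^2du+T^{-3/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Mellin} with $\sigma=0$, Plancherel's formula and \eqref{eq:SP}, the left side is $\ll\int_0^\infty|F_v|^2du$. It remains to bound the two tails.

For $u\le2Y$ only $n\le6TY$ occur, so we may replace $L$ in \eqref{eq:Mellin} by the corresponding partial sum. By Plancherel's formula, \eqref{eq:MVT} and \eqref{eq:RS}, this range contributes $\ll T^{-2}\cdot TY=T^{-3/4}$.

For $u\ge Y^3/2$ we use Ramachandra's reflection method \cite{Ram}. Take $\sigma=-1$, apply \eqref{eq:FE}, and split the dual series at $n=TY$. For $n\le TY$ move back to $\sigma=0$, which gives $O(T^{-3/4})$ as before. The part $F^\flat$ with $n>TY$ satisfies, by Plancherel's formula on $\sigma=-1$,
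\[
\int_0^\infty|uF^\flat(u)|^2du\ll T^{-4}\,T^6\sum_{n>TY}\frac{|\lambda(n)|^2}{n^3}(T+n)\ll\frac TY .
\]
It therefore contributes $\ll TY^{-7}=T^{-3/4}$.
\end{proof}

\subsection{The test vector}
By Lemma \ref{lem:whit}(3) there is $W_0\in\mathcal W$ with
\begin{equation}\label{eq:vector}
K_{W_0}(a,\xi,\ell)=w(a/T)\,w_0(Y\log(a/\xi^2))\,w_0(\ell/Y)\qquad(a,\xi>0),
\end{equation}
and which vanishes on the rest of $\sN_2(\R)\backslash GL_2(\R)$. Put $\phi=\phi_{W_0}$ and recall \eqref{eq:Zdef}.

\begin{lemma}\label{lem:Zak}
We have $\mathcal Z\phi(\sn(x,y,z)\st(r))=e(z)\sum_{d\in\Z}e(dy)F(x+d,r)$.
\end{lemma}

\begin{proof}
Write $\sn(x,y,z)=\sn(0,y,z)\sn(x,0,0)$. If $\delta$ has bottom row $(c,d)$, the corresponding term in Lemma \ref{lem:whit}(1) depends on $y$ and $z$ through the factor $e(m(cz+dy))$. So $\mathcal Z$ selects $m=c=1$. Take $\delta=\left(\begin{smallmatrix}0&-1\\1&d\end{smallmatrix}\right)$ and put $u=x+d$. The terms with $u=0$ vanish, and otherwise
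\[
\begin{pmatrix}n&\\&1\end{pmatrix}\delta\begin{pmatrix}1&x\\&1\end{pmatrix}\begin{pmatrix}1&\\&r\end{pmatrix}=\begin{pmatrix}1&-n/u\\&1\end{pmatrix}\begin{pmatrix}n/u&0\\1&ru\end{pmatrix}.
\]
Now use \eqref{eq:vector} and $w_0(1/Y)=1$.
\end{proof}

For $Y^{-1}\le R\le Y$ and $\mathcal T\subset(\R/\Z)^2$ put
\[
I(R;\mathcal T)=\int_R^{2R}\iint_{\mathcal T}|\mathcal Z\phi(\sn(x,y,0)\st(r))|^2\,dx\,dy\,\frac{dr}r .
\]

\subsection{Dissection and deduction of Theorem \ref{thm:main}}
Let $d$ be a positive integer and $\Lambda\in\{1,2,4,\dots\}$. We call $(d,\Lambda)$ an \emph{$R$-major pair} if
\begin{equation}\label{eq:majA}
d\Lambda\le R,
\end{equation}
or if
\begin{equation}\label{eq:majB}
d\Lambda^{3/2}\le Y\quad\text{and}\quad d^2\rad(d)\Lambda^{3/2}\le YR^{3/2}.
\end{equation}
Let $\mathfrak M(R)\subset\R$ be the union of the intervals $|x-c/d|\le\Lambda/(YR)$ over all $R$-major pairs and all integers $c$ coprime to $d$. This set is symmetric and $1$-periodic. Let
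\[
\mathfrak m=\{(x,y)\in(\R/\Z)^2:\ x\notin\mathfrak M(R),\ y\notin\mathfrak M(1/R)\}.
\]

\begin{proposition}\label{prop:major}
For $Y^{-1}\le R\le Y$ we have $I(R;(\R/\Z)^2\setminus\mathfrak m)\ll T^{-1+\eps}$.
\end{proposition}

\begin{proposition}\label{prop:minor}
For $Y^{-1}\le R\le Y$ we have $I(R;\mathfrak m)\ll T^{-1+\eps}$.
\end{proposition}

These are proved in Sections \ref{sec:major} and \ref{sec:minor}. Together with Lemma \ref{lem:Zak} and Parseval's identity in $y$, they give
\[
\int_{1/Y}^{Y}\int_0^\infty|F(u,r)|^2du\,\frac{dr}r\ll T^{-1+\eps}.
\]
If $2Y\le u\le Y^3/2$, then $F(u,\cdot)$ is supported in $[1/Y,Y]$. Since $\omega(0)>0$, formula \eqref{eq:rPlanch} shows that some $|v|\le Y$ satisfies
\[
\int_{2Y}^{Y^3/2}|F_v(u)|^2du\ll YT^{-1+\eps}=T^{-3/4+\eps}.
\]
By Lemma \ref{lem:tails}, the moment over $[2\pi T,4\pi T]$ is $O(T^{5/4+\eps})$. Summing dyadically, and replacing $f$ by its dual for negative $t$, we obtain Theorem \ref{thm:main}.

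\section{Summation formulas: proof of Proposition \ref{prop:major}}\label{sec:major}

\subsection{Result statement}
Let $\mathfrak M^+(R)$ be defined like $\mathfrak M(R)$ but with all radii doubled. For a fixed $w^+\in C_c^\infty(0,\infty)$, let $F_v^+$ be $F_v$ with $w$ replaced by $w^+$.

\begin{lemma}\label{lem:arcs}
For $Y^{-1}\le R\le Y$ and $|v|\le YT^\eps$,
\[
\int_{u\asymp Y^2/R,\ u\in\mathfrak M^+(R)}|F_v^+(u)|^2du\ll T^{-3/4+\eps}.
\]
\end{lemma}

We first deduce Proposition \ref{prop:major} from this. By Lemma \ref{lem:Zak} and Parseval's identity in $y$, the points with $x\in\mathfrak M(R)$ contribute
\[
\int_R^{2R}\int_{\mathfrak M(R)}|F(u,r)|^2du\,\frac{dr}r .
\]
Here $u\asymp Y^2/R$. By \eqref{eq:rPlanch} and Lemma \ref{lem:arcs} with $w^+=w$, this is $\ll Y^{-1}T^{-3/4+\eps}=T^{-1+\eps}$.

\subsection{Poisson}
Now consider the points with $y\in\mathfrak M(1/R)$. Let $\widehat F(\eta,r)=\int F(u,r)e(-u\eta)du$. Poisson summation gives
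\[
\sum_de(dy)F(x+d,r)=\sum_ke(x(k-y))\widehat F(k-y,r).
\]
By Parseval's identity in $x$, these points contribute
\begin{equation}\label{eq:yarcs}
\int_R^{2R}\int_{\mathfrak M(1/R)}|\widehat F(\eta,r)|^2d\eta\,\frac{dr}r .
\end{equation}
In $\widehat F$ the phase $-n/u-u\eta$ has derivative $n/u^2-\eta$, where $n/u^2\asymp T/u\asymp RY^2$. Each derivative of the weights costs only $O(Y/u)$. Integration by parts therefore restricts \eqref{eq:yarcs} to positive $\eta\asymp RY^2$, with negligible error.

Formulas \eqref{eq:Fv} and \eqref{eq:rPlanch} remain valid after a Fourier transform in $u$. Also $\|F_v\|_2\ll(T+|v|)^{O(1)}$ by \eqref{eq:Mellin}. So it suffices to show, for $|v|\le YT^\eps$, that
\begin{equation}\label{eq:dualarcs}
\int_{\eta\asymp RY^2,\ \eta\in\mathfrak M(1/R)}|\widehat F_v(\eta)|^2d\eta\ll T^{-3/4+\eps}.
\end{equation}

For $\eta>0$, the Fourier transform sends $u^{-1/2+i\tau}$ to $\mathcal G(\tau)\eta^{-1/2-i\tau}$, where $\mathcal G(\tau)=\Gamma(1/2+i\tau)(2\pi i)^{-1/2-i\tau}$. The function $\mathcal G$ is bounded, and $\mathcal G(\tau)e^{-i\vartheta(\tau)}$ is flat. From \eqref{eq:Mellin} and \eqref{eq:FE},
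\[
\overline{\widehat F_v(\eta)}=\frac1{2\pi}\int L(f,1/2+it)\,\overline{\mathcal X(it)\mathcal V_w(it+iv)\mathcal G(t-2v)}\ \eta^{it-1/2-2iv}dt .
\]
Choose $w^+$ equal to $1$ on $[1/3,4]$. For $t\asymp T$, the $j$th derivative of
\[
3\vartheta(t)-2\vartheta(t+v)-\vartheta(t-2v)
\]
is $\ll v^2T^{-1-j}\ll T^{-j}$, because the terms of order $0$ and $1$ in $v$ cancel. By \eqref{eq:SP}, the conjugated factor in the last integral is thus $\mathcal V_{w^+}(it+iv)m_v(t)$ up to a negligible error, where $m_v$ is flat and supported on $t\asymp T$.

Write $m_v(t)=\int\widehat m_v(a)e^{iat/T}da$, where $\widehat m_v(a)\ll_j(1+|a|)^{-j}$. Comparing with \eqref{eq:Mellin} for $w^+$, we find that
\[
|\widehat F_v(\eta)|\ll\int_{|a|\le T^\eps}|F_v^+(\eta e^{a/T})|\,da+T^{-100}\qquad(\eta\asymp RY^2).
\]
The dilation moves $\eta$ by $O(RY^{-2}T^\eps)$, whereas the intervals in $\mathfrak M(1/R)$ have radius at least $R/Y$. So Lemma \ref{lem:arcs}, with $1/R$ in place of $R$, gives \eqref{eq:dualarcs}. This proves Proposition \ref{prop:major}, given Lemma \ref{lem:arcs}.

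\subsection{Voronoi}
We turn to the proof of Lemma \ref{lem:arcs}. Put $H=Y^2/R$ and $N=TH$. For $u\asymp H$ only $n\asymp N$ occur in $F_v^+(u)$. We insert a smooth cutoff to this range and remove $w^+$ by Mellin inversion, which changes $v$ by $O(T^\eps)$. We then substitute $\alpha=1/u$. Since $H^2/N^2=T^{-2}$, it suffices to prove that
\begin{equation}\label{eq:goal}
\int_{\alpha\asymp1/H,\ 1/\alpha\in\mathfrak M^+(R)}\Big|\sum_n\lambda(n)n^{iv}e(-n\alpha)V(n/N)\Big|^2d\alpha\ll Y^5T^\eps
\end{equation}
for a fixed $V\in C_c^\infty(0,\infty)$.

An interval $|u-c/d|\le2\Lambda/(YR)$ that meets our range has $c\asymp Hd$. On it we have $\alpha=d/c+\theta$ with $\theta\ll Y\Lambda/N$. By Lemma \ref{lem:convert}, and up to a negligible error, it contributes to \eqref{eq:goal}
\[
\ll\int_{|t|\le Y\Lambda T^\eps}|\mathcal D(t,d/c)|^2dt,\qquad \mathcal D(t,d/c)=\sum_n\frac{\lambda(n)}{n^{1/2+it}}e\Big(-\frac{nd}c\Big)V\Big(\frac nN\Big).
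\]
At the cost of $T^\eps$ we may fix $\Lambda$ and restrict to $d\sim D$, $\rad(d)\sim\rho$ and $1+|t|\sim U$, where $1\le U\le Y\Lambda T^\eps$. We may also assume that all our $d$ satisfy \eqref{eq:majA}, or that all satisfy \eqref{eq:majB}. Let $\mathcal J$ be the resulting sum over $d$ and $c$ of $\int|\mathcal D|^2dt$. We must show that $\mathcal J\ll Y^5T^\eps$. Put
\[
Q=HD=\frac{DY^2}R,\qquad M_0=\frac{Q^3U^3}N=\frac{D^3U^3}{R^2}.
\]

Apply Lemma \ref{lem:vor} to $\mathcal D(t,d/c)$. The integral there becomes
\[
\frac1{2\pi i}\int_{(0)}\mathcal X_\pm(s+it)\Big(\frac{n_1^2n_2}{c^3}\Big)^{s+it}N^s\widetilde V(s)\,ds .
\]
Moving the contour far to the left shows that the terms with $n_1^2n_2>M_0T^\eps$ are negligible. If $U>T^\eps$, we may also truncate to $|\operatorname{Im}s|\le|t|/2$ and move far to the right without meeting a pole. In that case the terms with $n_1^2n_2<M_0T^{-\eps}$ are negligible too.

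For the other terms we stay on $\operatorname{Re}s=0$, where $\mathcal X_\pm\ll1$. Cauchy's inequality gives, up to a negligible error,
\begin{equation}\label{eq:J}
\mathcal J\ll\frac{T^\eps}Q\max_{M,\pm}\sum_{n_1}\sum_d\sum_{\substack{b\asymp Q/n_1\\(b,d)=1}}\int_{|t|\le UT^\eps}\Big|\sum_{n_2\asymp M/n_1^2}\frac{\lambda(n_2,n_1)}{n_2^{1/2}}S(\pm\bar d,n_2;b)n_2^{it}\Big|^2dt .
\end{equation}
Here $1\le M\le M_0T^\eps$, and $M\ge M_0T^{-\eps}$ if $U>T^\eps$. We shall apply Lemma \ref{lem:DLY} with $X=n_1$ and sum over $n_1$ by the second bound in \eqref{eq:RS}.

\subsection{Applying the large sieve}
Suppose first that \eqref{eq:majA} holds, so that $D\Lambda\le R\le Y$. Then \eqref{eq:LS1} gives
\[
\mathcal J\ll T^\eps(Q^2U+M_0)\ll T^\eps\Big(\frac{Y^5D^2\Lambda}{R^2}+\frac{Y^3D^3\Lambda^3}{R^2}\Big)\ll Y^5T^\eps .
\]

Now suppose that \eqref{eq:majB} holds. There are $O(\rho T^\eps)$ values of $d$, and
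\begin{equation}\label{eq:Rbound}
D\Lambda^{3/2}\le Y,\qquad R^{-1}\le Y^{2/3}(D^2\rho)^{-2/3}\Lambda^{-1}.
\end{equation}
If $U\le T^\eps$, then Weil's bound and \eqref{eq:RS}, applied to the dual sum, give $|\mathcal D|^2\ll M_0T^\eps$. Hence
\[
\mathcal J\ll T^\eps\rho QM_0\ll T^\eps\rho D^4Y^2R^{-3}\ll Y^4T^\eps .
\]
If $U>T^\eps$, we cut the integral in \eqref{eq:J} into intervals of length $U_1\in[1,U]$ and use \eqref{eq:LS2} on each. This gives $\mathcal J\ll T^\eps(\mathcal A_1/U_1+\mathcal A_2U_1)$, where
\[
\mathcal A_1=\frac{\rho D^3U^4+\rho^{1/2}D^{5/2}U^{5/2}Y^2}{R^2},\qquad \mathcal A_2=\frac{\rho^{1/2}D^{3/2}Y^4}{RU^{1/2}} .
\]
The best choice of $U_1$ yields $\mathcal J\ll T^\eps(\mathcal A_1/U+\mathcal A_2+\sqrt{\mathcal A_1\mathcal A_2})$. By \eqref{eq:Rbound} and $1\le U\le Y\Lambda T^\eps$,
\begin{align*}
\mathcal A_1/U&\ll T^\eps(Y^{13/3}D^{1/3}\Lambda+Y^{29/6})\ll Y^5T^\eps,\\
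\mathcal A_2&\ll Y^{14/3}D^{1/6}\ll Y^5,\\
\mathcal A_1\mathcal A_2&\ll T^\eps(Y^{19/2}(D\Lambda)^{1/2}+Y^{10})\ll Y^{10}T^\eps .
\end{align*}
This proves \eqref{eq:goal}, and with it Lemma \ref{lem:arcs}.

\section{Bounding a Poincar\'e series: proof of Proposition \ref{prop:minor}}\label{sec:minor}

\subsection{Derivatives of the test vector}
Recall $X_1,\dots,X_4$ from \eqref{eq:Xdef}.

\begin{lemma}\label{lem:deriv}
If $X$ is any fixed product of the $X_i$, then $\|X\phi\|^2\ll T^{-1}$.
\end{lemma}

\begin{proof}
We compute how the $E_{ij}$ act on $K_W$. Since $E_{11}+E_{22}+E_{33}$ acts by zero, matrix multiplication gives
\begin{equation}\label{eq:easyops}
E_{11}-E_{33}=2a\partial_a+\xi\partial_\xi+2\ell\partial_\ell,\qquad E_{21}=\xi\partial_\ell .
\end{equation}

For $E_{31}$ and $E_{32}$ we use the center of the enveloping algebra. Write $X\equiv X'$ if $(XW)(1)=(X'W)(1)$ for all $W\in\mathcal W$. This relation is preserved under right multiplication, and $E_{12}\equiv E_{23}\equiv2\pi i$, $E_{13}\equiv0$. Put $\mathsf A_{jk}=E_{jk}+(s+j-1)\delta_{jk}$. The Capelli determinant
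\[
\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\mathsf A_{1\sigma(1)}\mathsf A_{2\sigma(2)}\mathsf A_{3\sigma(3)}
\]
is central \cite[\S7.1]{Mol}, so it acts on $\mathcal W$ by a scalar polynomial in $s$. On the other hand it is
\[
\equiv\mathsf A_{11}\mathsf A_{22}\mathsf A_{33}-2\pi iE_{32}(E_{11}+s)-2\pi iE_{21}(E_{33}+s+2)+(2\pi i)^2E_{31}.
\]
Comparing first the coefficients of $s$ and then the constant terms, we obtain
\begin{equation}\label{eq:capelli}
\begin{aligned}
E_{32}&\equiv-E_{21}+q_2(E_{11},E_{22}),\\
E_{31}&\equiv(2\pi i)^{-1}E_{21}(E_{33}-E_{11}+2)+q_3(E_{11},E_{22}),
\end{aligned}
\end{equation}
where $q_j$ is a polynomial of degree at most $j$ depending only on $f$.

Let $\mathsf b=\left(\begin{smallmatrix}a&0\\\ell&\xi\end{smallmatrix}\right)$. Then
\[
\mathsf bE_{31}\mathsf b^{-1}=a^{-1}E_{31},\qquad \mathsf bE_{32}\mathsf b^{-1}=\xi^{-1}E_{32}-\ell(a\xi)^{-1}E_{31}.
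\]
Differentiating $\mathsf b$ on the left along $E_{11}$, $E_{22}$, $E_{21}$ gives the operators $a\partial_a$, $\xi\partial_\xi+\ell\partial_\ell$, $a\partial_\ell$, and products are composed in reverse order. Applying \eqref{eq:capelli} to the right translate of $W$ by $\mathsf b$, we find that on $K_W$
\begin{equation}\label{eq:hardops}
\begin{aligned}
E_{31}&=-(2\pi i)^{-1}(2a\partial_a+\xi\partial_\xi+\ell\partial_\ell)\partial_\ell+a^{-1}q_3(a\partial_a,\xi\partial_\xi+\ell\partial_\ell),\\
E_{21}+E_{32}&=(\xi-a/\xi)\partial_\ell+\xi^{-1}q_2(a\partial_a,\xi\partial_\xi+\ell\partial_\ell)-(\ell/\xi)E_{31}.
\end{aligned}
\end{equation}

Consider the class of functions $k(a/T,Y\log(a/\xi^2),\ell/Y)$ on $a,\xi>0$, where $k$ is supported in $[1/2,3]\times[-1,1]^2$ and each derivative of $k$ is bounded uniformly in $T$. It contains $K_{W_0}$. It is preserved by
\[
2a\partial_a+\xi\partial_\xi,\qquad Y^{-1}a\partial_a,\qquad Y^{-1}\xi\partial_\xi,\qquad Y\partial_\ell,
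\]
and by multiplication by $(a/Y^4)^{\pm1}$, $(\xi/Y^2)^{\pm1}$, $\ell/Y$ and $(\xi-a/\xi)/Y$. By \eqref{eq:easyops} and \eqref{eq:hardops} it is therefore preserved by each $X_i$. A member of the class is bounded, and its support has volume $\ll TY^2$ and lies in the region $a\asymp T$, $\xi\asymp Y^2$. Lemma \ref{lem:whit}(2) completes the proof.
\end{proof}

\subsection{Duality}
Let $c_0>0$ be a small absolute constant, and put
\[
\mathcal B=\{e^{s_1X_1}e^{s_2X_2}e^{s_3X_3}e^{s_4X_4}:0\le s_i\le c_0\},\qquad \mathcal E=\bigcup_{R\le r\le2R}\sN\,\st(r)\,\mathcal B .
\]
Let $\sn^-(\alpha,\beta,\kappa)$ be the lower unipotent matrix with entries $\alpha,\beta,\kappa$ in positions $(2,1)$, $(3,2)$, $(3,1)$. Then
\begin{equation}\label{eq:box}
e^{s_2X_2}e^{s_3X_3}e^{s_4X_4}=\sn^-\Big(s_2+\frac{s_3}Y,\ s_2,\ Ys_4+\frac{s_2^2}2+\frac{s_2s_3}Y\Big).
\end{equation}
This change of variables is injective and its Jacobian has absolute value $1$. So Haar measure on $\mathcal E$ is comparable to $dx\,dy\,dz\,r^{-1}dr\,ds_1\cdots ds_4$.

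For any smooth function $h$ on $G$ we have
\[
|h(g)|^2\ll\int_0^{c_0}\big(|h(ge^{sX_i})|^2+|X_ih(ge^{sX_i})|^2\big)ds .
\]
Apply this to $\mathcal Z\phi$ with $i=1,2,3,4$ in turn. It shows that $I(R;\mathfrak m)$ is bounded by a constant times a sum of sixteen terms $\|\Psi\|^2=\int_{\Gamma_\infty\backslash G}|\Psi|^2$. Each $\Psi$ is the restriction of $\mathcal ZX\phi$ to
\[
\{\sn(x,y,z)\st(r)b:\ (x,y)\in\mathfrak m,\ z\in\R,\ R\le r\le2R,\ b\in\mathcal B\},
\]
where $X$ is a product of distinct $X_i$.

The function $\Psi$ is left $\Gamma_\infty$-invariant and satisfies $\Psi(\sn(0,0,z)g)=e(z)\Psi(g)$. Define the Poincar\'e series $P(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Psi(\gamma g)$. Unfolding and Lemma \ref{lem:deriv} give
\[
\|\Psi\|^2=\int_{\Gamma_\infty\backslash G}X\phi\cdot\overline\Psi=\langle X\phi,P\rangle\ll T^{-1/2}\|P\| .
\]
Proposition \ref{prop:minor} is thus reduced to the bound
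\begin{equation}\label{eq:Pgoal}
\|P\|^2=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\int_{\Gamma_\infty\backslash G}\Psi(\gamma g)\overline{\Psi(g)}\,dg\ll T^\eps\|\Psi\|^2 .
\end{equation}
We sort the terms according to the integers $A_1=\gamma_{31}$ and $A_2=(\gamma^{-1})_{31}$.

\subsection{The diagonal term}

\begin{lemma}\label{lem:shape}
Let $R\le r\le2R$ and $b\in\mathcal B$, and suppose $g_0\st(r)b\in\mathcal E$. Then the bottom row of $g_0$ and the first column of $g_0^{-1}$ have the form
\[
u_1(\kappa,\ \beta/r,\ 1)\qquad\text{and}\qquad u_2(1,\ -r\alpha,\ \alpha\beta-\kappa)^{\mathsf T},
\]
where $u_1,u_2\asymp1$ are positive and, with absolute implied constants,
\begin{equation}\label{eq:abk}
\alpha,\beta\ll c_0,\qquad\alpha-\beta\ll c_0/Y,\qquad\kappa\ll Y .
\end{equation}
\end{lemma}

\begin{proof}
We have $g_0\in\sN\st(r')b'b^{-1}\st(r)^{-1}$ with $r'\asymp r$ and $b'\in\mathcal B$. By \eqref{eq:box}, the elements of $\mathcal B$ have the form $e^{sX_1}\sn^-(\alpha,\beta,\kappa)$ with $s\ll1$ and \eqref{eq:abk}. The entries $\alpha$ and $\beta$ add under multiplication, and conjugation by $e^{sX_1}$ scales them by the same factor. So $b'b^{-1}$ has this form too. Hence $g_0\in\sN\,\mathsf d\,\sn^-(r\alpha,\beta/r,\kappa)$, where $\mathsf d$ is diagonal with positive entries $\asymp1$.
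\end{proof}

Suppose that $\gamma$ contributes to \eqref{eq:Pgoal} and $A_1A_2=0$. Lemma \ref{lem:shape} applies to $g_0=\gamma\sn$ for some $\sn\in\sN$, and gives $A_1/u_1+A_2/u_2=\alpha\beta\ll c_0^2$. For small $c_0$ this forces $A_1=A_2=\alpha\beta=0$. Then $\alpha,\beta\ll c_0/Y$. Since $Y^{-1}\le r\le2Y$, the integers $\gamma_{32}=u_1\beta/r$ and $(\gamma^{-1})_{21}=-u_2r\alpha$ are $O(c_0)$, and so they vanish. Thus $\gamma$ is upper triangular with positive diagonal, that is, $\gamma\in\Gamma_\infty$. This term contributes $\|\Psi\|^2$.

\subsection{Character sum bounds}
Now let $A_1A_2\ne0$. Then $\gamma=\sn'\sw\sn$, where $\sn=\sn(x,y,z)$ and $\sn'=\sn(x',y',z')$ are uniquely determined and rational, and
\[
\sw=\sw(A_1,A_2)=\begin{pmatrix}&&1/A_2\\&-A_2/A_1&\\A_1&&\end{pmatrix}.
\]
Note that $\sw^{-1}=\sw(A_2,A_1)$. With $k=A_2/A_1$ we have
\begin{equation}\label{eq:gamma}
\gamma=\begin{pmatrix}A_1z'&A_1xz'-kx'&A_1zz'-kx'y+1/A_2\\A_1y'&A_1xy'-k&A_1y'z-ky\\A_1&A_1x&A_1z\end{pmatrix},
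\end{equation}
and the first column of $\gamma^{-1}$ is $A_2(xy-z,\,-y,\,1)^{\mathsf T}$.

Let $\mathcal R$ be the set of pairs $(\sn',\sn)\in\Gamma_\infty\backslash\sN(\Q)\times\sN(\Q)/\Gamma_\infty$ with $\sn'\sw\sn\in\Gamma$. Let $\Phi'$ and $\Phi$ be functions on these two coset spaces, each transforming by $e(z)$ under $\sn(0,0,z)$. Then $|\Phi|$ depends only on $(x,y)\in(\Q/\Z)^2$. We write $\|\Phi\|^2$ for the sum of $|\Phi|^2$ over the classes $(x,y)$ that occur in $\mathcal R$, and similarly for $\Phi'$.

\begin{lemma}\label{lem:char}
Let $\Delta=\gcd(A_1,A_2)$ and $\mathfrak g(A_1,A_2)=\Delta\prod_{p\mid\Delta}8p^{-1/2}$. Then
\[
\Big|\sum_{(\sn',\sn)\in\mathcal R}\Phi'(\sn')\Phi(\sn)\Big|\le\mathfrak g(A_1,A_2)\|\Phi'\|\,\|\Phi\| .
\]
\end{lemma}

\begin{proof}
By strong approximation, $\sN(\Q)/\sN(\Z)$ is the restricted product of the spaces $\sN(\Q_p)/\sN(\Z_p)$, and likewise for cosets on the other side. Integrality is a local condition, and $e(z)$ factors into characters $\psi$ of $\Q_p$ with kernel $\Z_p$. So our bilinear form is a tensor product of local forms, and their norms multiply.

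Fix $p$ and let $q$ be the $p$-part of $\Delta$. We abbreviate $\Phi(\sn(x,y,z))$ to $\Phi(x,y,z)$. For $a\in\Z_p$ the invariance properties give
\begin{equation}\label{eq:period}
\begin{gathered}
\Phi(x+a,y,z)=\Phi(x,y,z),\qquad \Phi'(x',y'+a,z')=\Phi'(x',y',z'),\\
\Phi'(x'+a,y',z')=\psi(-ay')\Phi'(x',y',z').
\end{gathered}
\end{equation}
Given $(x,y)$, the integrality of $A_1z$ and $A_2(xy-z)$ leaves at most $q$ classes $z$ modulo $\Z_p$, and $\sn$ determines the coset of $\sn'$. Passing to $\gamma^{-1}$ gives the same count for fixed $(x',y')$. By Schur's test,
\begin{equation}\label{eq:trivial}
\sum|\Phi'(\sn')\Phi(\sn)|\le q\|\Phi'\|\,\|\Phi\| .
\end{equation}
This settles the case $q=1$.

Let $p\mid q$. Replacing $\gamma$ by $\gamma^{-1}$ and conjugating if necessary, we may assume that $k\in\Z_p$. Then $A_1\Z_p=q\Z_p$. Put
\[
B=A_1x,\qquad C=A_1z,\qquad B'=A_1y',\qquad C'=A_1z'.
\]
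These lie in $\Z_p$, and the middle entry of \eqref{eq:gamma} shows that $q\mid BB'$. We split the sum into three parts.

\textbf{Case (1): $p\mid B$ and $p\mid B'$.} Then $C$ and $C'$ are units. For $s\in\Z_p^\times$, the map $\gamma\mapsto\diag(1,1,s)\gamma\diag(s^{-1},1,1)$ permutes these terms. It sends $\sn$ to $\sn(sx,y,sz)$ and $\sn'$ to $\sn(x',y'/s,z'/s)$. If $s\equiv1\pmod{q/p}$, then by \eqref{eq:period} it multiplies the summand by
\[
\psi\Big(\frac{(s-1)C+(s^{-1}-1)C'}{A_1}\Big).
\]
We average over such $s$. If $q=p$, the average has modulus at most $2\sqrt p/(p-1)\le4/\sqrt p$ by Weil's bound. By \eqref{eq:trivial} this part then has norm at most $4q/\sqrt p$.

If $p^2\mid q$, the average vanishes unless $C\equiv C'\pmod p$. The top left entry of $\gamma^{-1}\gamma$ gives $(A_2xy-kC)C'\equiv1\pmod p$. So for given $(x,y)$ at most two classes $C$ modulo $p$ survive, and hence at most $2q/p$ terms. Schur's test gives the norm bound $(2q/p)^{1/2}q^{1/2}\le4q/\sqrt p$.

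\textbf{Case (2): $p\nmid B'$.} Then $x\in\Z_p$, and we may take $x=0$. Hence $C$ is a unit. The $(2,3)$ entry of \eqref{eq:gamma} gives $A_2y\equiv B'C\pmod q$, so $A_2y=1/m$ for a unit $m$. The $(1,3)$ entry gives
\[
CC'-x'/m+1/k\in q\Z_p .
\]
Thus $x'\in m/k+\Z_p$. We may take $x'=m/k$, and then $q\mid C'$. Conversely, these conditions make $\gamma$ integral. So this part of the sum equals
\[
\sum_{m\in(\Z_p/A_2\Z_p)^\times}\ \sum_{B'\in(\Z_p/q\Z_p)^\times}\psi\Big(\frac1{mB'A_1}\Big)\Phi\Big(0,\frac1{mA_2},0\Big)\Phi'\Big(\frac mk,\frac{B'}{A_1},0\Big).
\]
Write $m=m_0+ka$, with $m_0$ in a fixed set of representatives modulo $k$ and $a$ modulo $q$. Distinct $m_0$ involve disjoint sets of classes $(x,y)$, and also of classes $(x',y')$. By \eqref{eq:period} it suffices to bound, for each $m_0$, the norm of the matrix
\[
\psi\Big(\frac1{A_1}\Big(\frac1{mB'}-aB'\Big)\Big)
\]
with rows indexed by $a$ and columns by $B'$.

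If $k$ is a unit, take $m_0=0$. Then $a$ is a unit and the entry depends only on $aB'$. The singular values are the moduli of twisted Kloosterman sums, so the norm is at most $2q/\sqrt p$ by \eqref{eq:twisted}.

If $p\mid k$, let $a_1,a_2$ correspond to $m_1,m_2$. The inner product of these two rows is
\[
\sum_{B'}\psi\Big(\frac{a_2-a_1}{A_1}\Big(B'+\frac k{m_1m_2B'}\Big)\Big).
\]
Since $p\mid k$, the map $B'\mapsto B'+k/(m_1m_2B')$ permutes the units modulo $q$. So this is the Ramanujan sum $c_q(a_1-a_2)$. The matrix of these sums has eigenvalues $0$ and $q$. The norm is therefore $\sqrt q\le q/\sqrt p$.

\textbf{Case (3): $p\nmid B$.} Reflection in the antidiagonal reverses products, fixes $\sw$, and sends $\sn(x,y,z)$ to $\sn(y,x,z)$. It reduces this case to Case (2).

Adding the three parts gives the local bound $8q/\sqrt p$.
\end{proof}

Let $\mathcal P(A_1,A_2)\subset\Q^2$ be the set of $(x,y)$ whose class occurs in $\mathcal R$.

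\begin{lemma}\label{lem:moduli}
Let $x_0,y_0\in\Q$ have reduced denominators $d_1,d_2$, and put $\rho=\max(\rad(d_1),\rad(d_2))$. For $1\le A\le T$,
\[
\sum_{\substack{|A_1|\asymp|A_2|\asymp A\\(x_0,y_0)\in\mathcal P(A_1,A_2)}}\mathfrak g(A_1,A_2)\ll T^\eps\frac{A^2}{d_1d_2}\min\bigg(1,\Big(\frac{d_1d_2}{A\rho}\Big)^{1/2}\bigg).
\]
The sum is empty unless $d_1,d_2\ll A$.
\end{lemma}

\begin{proof}
Write the bottom row of $\gamma$ as $(A_1,B_1,C_1)$ and the first column of $\gamma^{-1}$ as $(C_2,B_2,A_2)^{\mathsf T}$. Both are primitive, and
\[
A_1C_2+B_1B_2+C_1A_2=0 .
\]
Put $e_i=\gcd(A_i,B_i)=|A_i|/d_i$. The displayed relation gives $e_1\mid A_2$ and $e_2\mid A_1$, so $e_i\mid\Delta$. It also gives $\Delta\mid B_1B_2$, and hence
\[
\Delta\mid\gcd(A_1A_2,A_1B_2,B_1A_2,B_1B_2)=e_1e_2 .
\]
Let $h_i=|A_i|/\Delta$, $l_i=\Delta/e_i$ and $l=l_1l_2$. Then $d_i=h_il_i$ and $h_1\asymp h_2$, and $\Delta=jl$ for an integer $j$.

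There are $O(T^\eps)$ choices of $h_1,h_2$. Once they are fixed, $j$ determines $|A_1|$ and $|A_2|$, and $j\asymp J:=A(ld_1d_2)^{-1/2}$. In particular $J\gg1$. By \eqref{eq:rad}, the sum over $j$ is
\[
\ll T^\eps J^{3/2}l\rad(l)^{-1/2}=T^\eps\frac{A^2}{d_1d_2}\big(J\rad(l)\big)^{-1/2}.
\]
Finally, $J\asymp Ah_i/(d_1d_2)$ and $h_i\rad(l)\ge\rad(d_i)$ for $i=1,2$. So $J\rad(l)\gg\max(1,A\rho/(d_1d_2))$.
\end{proof}

\subsection{Reduction to counting}
The group $\Gamma_\infty$ acts freely on the right on the cosets with $A_1A_2\ne0$. So the terms of \eqref{eq:Pgoal} with given $A_1,A_2$ add up to
\[
\int_G\sum_{(\sn',\sn)\in\mathcal R}\Psi(\sn'\sw g)\overline{\Psi(\sn^{-1}g)}\,dg .
\]
The integrand vanishes unless both $g$ and $\sw g$ lie in $\mathcal E$. For such $g$ we apply Lemma \ref{lem:char} with $\Phi'(\sn')=\Psi(\sn'\sw g)$ and $\Phi(\sn)=\overline{\Psi(\sn^{-1}g)}$, and use $2\|\Phi'\|\|\Phi\|\le\|\Phi'\|^2+\|\Phi\|^2$. The substitution $g\mapsto\sw^{-1}g$ turns the term $\|\Phi'\|^2$ for $(A_1,A_2)$ into the term $\|\Phi\|^2$ for $(A_2,A_1)$. Hence
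\[
\|P\|^2\le\|\Psi\|^2+\sum_{A_1A_2\ne0}\mathfrak g(A_1,A_2)\sum_{(x_0,y_0)\in\mathcal P(A_1,A_2)/\Z^2}\int_G|\Psi(g)|^2\,\mathbf 1_{\mathcal E}(\sw\,\sn(x_0,y_0,0)g)\,dg .
\]
Write $g=\sn(x,y,z)\st(r)b$. Then $|\Psi(g)|$ is independent of $z$ and $1$-periodic in $x$ and $y$. With $r$ and $b$ understood, put
\[
\mu_{A_1,A_2}(x,y)=\operatorname{meas}\{z\in\R:\ \sw\,\sn(x,y,z)\st(r)b\in\mathcal E\}.
\]
We conclude that $\|P\|^2\le(1+\sup\mathcal O)\|\Psi\|^2$, where
\begin{equation}\label{eq:O}
\mathcal O=\sum_{A_1A_2\ne0}\mathfrak g(A_1,A_2)\sum_{(x_0,y_0)\in\mathcal P(A_1,A_2)}\mu_{A_1,A_2}(x+x_0,y+y_0)
\end{equation}
and the supremum is over $(x,y)\in\mathfrak m$, $R\le r\le2R$ and $b\in\mathcal B$.

\begin{lemma}\label{lem:measure}
Let $x,y\in\R$ and $|A_1|\sim A$. Let $\Lambda=\Lambda(x,y)$ be the least power of $2$ that is at least $\max(1,YR|x|,Y|y|/R)$, and put
\[
Z=1+A^2\Lambda^3Y^{-2}.
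\]
Then $\mu_{A_1,A_2}(x,y)\ll(AZ)^{-1}$. Moreover, $\mu_{A_1,A_2}(x,y)=0$ unless
\begin{equation}\label{eq:tube}
|A_2|\asymp A,\qquad A\Lambda\ll Y,\qquad rx+y/r\ll\frac Z{AY}.
\end{equation}
\end{lemma}

\begin{proof}
For $z$ in the set being measured, Lemma \ref{lem:shape} gives
\[
A_1(1,x,z)=u_1(\kappa,\beta/r,1),\qquad A_2(xy-z,-y,1)=u_2(1,-r\alpha,\alpha\beta-\kappa).
\]
Since $A_1$ and $A_2$ are nonzero integers, we get $|A_2|\asymp A\ll Y$ and $|z|\asymp|xy-z|\asymp1/A$. Put $\tilde x=rx$, $\tilde y=y/r$ and $\delta=\max(|\tilde x|,|\tilde y|)$. Then $\delta\ll1/A$. As $\Lambda\asymp1+Y\delta$, it follows that $A\Lambda\ll Y$ and $Z\asymp1+YA^2\delta^3$.

We have $\beta=\tilde x/z$ and $\alpha=\tilde y/(\tilde x\tilde y-z)$. The condition $\alpha-\beta\ll1/Y$ therefore implies
\begin{equation}\label{eq:linear}
(\tilde x+\tilde y)z-\tilde x^2\tilde y\ll\frac1{YA^2}.
\end{equation}
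This gives $\tilde x+\tilde y\ll A\delta^3+(AY)^{-1}\ll Z/(AY)$, which completes \eqref{eq:tube}.

If $Z\ll1$, the bound for $\mu$ follows from $z\ll1/A$. Otherwise we may assume that $YA^2\delta^3$ exceeds a large constant, and we claim that $|\tilde x+\tilde y|\gg A\delta^3$. If $|\tilde x+\tilde y|\ge\delta/2$, this holds because $A\delta^2\ll1$. If not, then $|\tilde x^2\tilde y|\ge\delta^3/4$, and the claim follows from \eqref{eq:linear}. So \eqref{eq:linear} confines $z$ to an interval of length $\ll(YA^3\delta^3)^{-1}\ll(AZ)^{-1}$.
\end{proof}

\subsection{Final steps}
We show that $\mathcal O\ll T^\eps$. Let $d_1,d_2$ be the reduced denominators of $x_0,y_0$ in \eqref{eq:O}. At the cost of a power of $\log T$, we may fix $\Lambda=\Lambda(x+x_0,y+y_0)$ and restrict to $|A_1|\sim A$, $d_1\sim D_1$ and $d_2\sim D_2$. By Lemmas \ref{lem:moduli} and \ref{lem:measure} we may assume that
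\begin{equation}\label{eq:sizes}
D_1,D_2\ll A\ll Y/\Lambda .
\end{equation}
The argument below is symmetric under exchanging the two coordinates and inverting $r$ and $R$. So we may also assume that $D_1\le RD_2$.

We have $|x+x_0|\le\Lambda/(YR)$ and $|y+y_0|\le\Lambda R/Y$. Since $(x,y)\in\mathfrak m$, the pair $(d_1,\Lambda)$ is not $R$-major and the pair $(d_2,\Lambda)$ is not $R^{-1}$-major. With $\rho$ as in Lemma \ref{lem:moduli}, this implies
\begin{equation}\label{eq:minor}
d_1\Lambda>R\qquad\text{and}\qquad d_1d_2\rho\Lambda^{3/2}>Y .
\end{equation}
Indeed, suppose the second inequality fails. If $d_1\le R^{3/2}d_2$, then $(d_1,\Lambda)$ satisfies \eqref{eq:majB}. Otherwise $(d_2,\Lambda)$ satisfies \eqref{eq:majB} with $1/R$ in place of $R$.

By Lemmas \ref{lem:moduli} and \ref{lem:measure}, a single point $(x_0,y_0)$ contributes to $\mathcal O$
\[
\ll T^\eps\min\bigg(\frac A{D_1D_2Z},\ \frac1Z\Big(\frac A{d_1d_2\rho}\Big)^{1/2}\bigg).
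\]
Since $Z\ge Z^{1/4}\ge(A\Lambda^{3/2}/Y)^{1/2}$, the second entry is at most $1$ by \eqref{eq:minor}. So each point contributes
\begin{equation}\label{eq:weight}
\ll T^\eps\min\Big(1,\frac A{D_1D_2Z}\Big).
\end{equation}

Distinct fractions with denominators $\sim D_i$ are $\gg D_i^{-2}$ apart. Thus there are $\ll1+D_1^2\Lambda/(YR)$ choices for $x_0$. For each of them, \eqref{eq:tube} leaves $\ll1+D_2^2RZ/(AY)$ choices for $y_0$. As $D_1\le RD_2$, the number of points is
\[
\ll1+\frac{D_1D_2\Lambda}Y+\frac{D_2^2RZ}{AY}+\frac{D_1^2D_2^2\Lambda Z}{AY^2}.
\]
Multiplying by \eqref{eq:weight}, we see that these points contribute
\[
\ll T^\eps\Big(1+\frac{A\Lambda}{Y}+\frac{D_2R}{D_1Y}+\frac{D_1D_2\Lambda}{Y^2}\Big).
\]
The second and fourth terms are $O(1)$ by \eqref{eq:sizes}. The third is $\ll R/(D_1\Lambda)\ll1$ by \eqref{eq:sizes} and \eqref{eq:minor}. Hence $\mathcal O\ll T^\eps$. This proves \eqref{eq:Pgoal} and Proposition \ref{prop:minor}, and completes the proof of Theorem \ref{thm:main}.

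\section{Proof of Theorem \ref{thm:shift}}
Put $h(x_1,x_2)=V(x_1/N,(x_2-x_1)/H)$. This function is supported on a set of area $O(NH)$ on which $x_1,x_2\asymp N$. It remains bounded under repeated application of $x_1\partial_1+x_2\partial_2$ and $(H/N)x_2\partial_2$. Its double Mellin transform therefore satisfies
\[
\widetilde h(1/2+it_1,1/2+it_2)\ll_jH(1+|t_1+t_2|)^{-j}(1+|t_2|H/N)^{-j}.
\]
By Mellin inversion, the sum in Theorem \ref{thm:shift} equals
\[
\frac1{4\pi^2}\iint L(f,1/2+it_1)L(f,1/2+it_2)\,\widetilde h(1/2+it_1,1/2+it_2)\,dt_1\,dt_2 .
\]
Cauchy's inequality and Theorem \ref{thm:main} bound this by $H(N/H)^{5/4+\eps}$. For the conjugated sum, replace $f$ by $\bar f$ in the second factor.

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:RS}]
We have $\sum_n|\lambda_g(n)|^2n^{-s}=\zeta(s)L(\mathrm{sym}^2g,s)/\zeta(2s)$, and $\mathrm{sym}^2g$ is a Hecke cusp form for $SL_3(\Z)$ by \cite{GJ}. Theorem \ref{thm:main}, the second moment of $\zeta$ and Cauchy's inequality give
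\[
\int_{-U}^U\Big|\frac{\zeta(1/2+it)L(\mathrm{sym}^2g,1/2+it)}{\zeta(1+2it)}\Big|dt\ll U^{9/8+\eps}.
\]
The coefficients are nonnegative. So the sum over $x/2<n\le x$ lies between two smooth sums whose weights $h$ pass from $0$ to $1$ on intervals of length $y$. These weights satisfy
\[
\widetilde h(1)=x/2+O(y),\qquad \widetilde h(1/2+it)\ll_jx^{1/2}(1+|t|)^{-1}(1+|t|y/x)^{-j}.
\]
Moving the contour to the critical line gives the main term with error $O(y+x^{1/2+\eps}(x/y)^{1/8})$. Take $y=x^{5/9}$ and sum over dyadic ranges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LNQ}]
It is shown in \cite[\S\S3--5]{LNQ} that the moment is bounded by $MT^{1+\eps}$ plus the supremum of
\[
MT^\eps\int_{|t|\asymp U}\Big|\sum_{r\sim R}r^{-1/2-it}\Big|\,\Big|\sum_n\frac{\lambda(n)}{n^{1/2-it}}V\Big(\frac nN\Big)\Big|\,dt
\]
over parameters $N,R,U$ with $R\ll T^{1/2+\eps}$ and $1\le U\le T^{1+\eps}/M$. Here $V$ is a fixed smooth weight. By Mellin inversion and Theorem \ref{thm:main}, the square of the sum over $n$ has integral $O(U^{5/4+\eps})$, uniformly in $N$. By Cauchy's inequality and \eqref{eq:MVT}, the supremum is
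\[
\ll MT^\eps\Big(T^{1/2}+\frac TM\Big)^{1/2}\Big(\frac TM\Big)^{5/8}\ll T^\eps\big(MT+T^{9/8}M^{-1/8}\big).
\]
The individual bounds follow as in \cite{LNQ}, on taking $M=T^{1/9}$ and using the nonnegativity of the central values.
\end{proof}

\end{document}
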